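\documentclass[a4paper]{amsart}

\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{maintheorem}{Theorem}
\renewcommand{\themaintheorem}{\Alph{maintheorem}}
\newtheorem{mainproposition}[maintheorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\cO}{\mathcal{O}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\operatorname{ev}}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Ob}{\operatorname{Ob}}

\begin{document}
\title{A factorial bound for Gromov--Witten invariants}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
 We prove that the genus $g$ Gromov--Witten invariants of every smooth complex projective variety, with algebraic insertions, are bounded by $(2g)!$ times an exponential in the genus and the degree, with the expected dependence on the number of insertions.
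 The proof bounds the virtual class by Hodge integrals, using only the positivity of nef vector bundles.
 On every Calabi--Yau threefold, it follows that the free energies of all genera converge on a common domain and that the topological string series has a convergent Borel transform.
 The order $(2g)!$ is attained whenever the Euler characteristic is nonzero.
\end{abstract}

\maketitle

\section{Introduction}
 The sheaf-counting theory of a Calabi--Yau threefold is now known to be governed by a single series.
 Feyzbakhsh--Thomas~\cite{FT} reduced generalized Donaldson--Thomas (DT) invariants of every rank to rank one, and the $\Gamma$-BMT inequalities of Rekuski~\cite{Rek} and Li--Liu--Perry--Zhao~\cite{LLPZ} make this reduction unconditional.
 By Pardon's proof of the MNOP conjecture~\cite{Par}, the rank one invariants are equivalent to the Gromov--Witten (GW) free energy
 \[
  F(\lambda,\omega)=\sum_{g}F_{g}(\omega)\lambda^{2g-2},\qquad F_{g}(\omega)=\sum_{\beta}N_{g,\beta}\,e^{-\omega\cdot\beta}.
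 \]
 These are statements about formal series.
 Physics predicts an analytic relation as well: the singularities of the Borel transform of $F$ should lie at central charges, with DT invariants as Stokes constants~\cite{GKKM,IM,DK}; see \cite{Gu} for a survey.
 This prediction presupposes that the $F_{g}$ converge on a common domain and grow at most like $(2g)!$, the rate proposed by Shenker~\cite{She} for closed string perturbation theory.

 Our main theorem proves this growth bound, and it needs no Calabi--Yau hypothesis.

 \begin{maintheorem}[Theorem \ref{theorem:bound}]
  \label{mainBound}
  Let $(X,H)$ be a smooth polarized complex projective variety and let $\Theta\subseteq H^{\bullet}(X,\mathbb{Q})$ be a finite set of algebraic classes.
  There exists $A>0$ such that
  \[
   \left|\langle\gamma_{1},\ldots,\gamma_{r}\rangle_{g,\beta}\right|\leq A^{g+r+H\cdot\beta}\,(2g)!\,r!
  \]
  for all $g,r\geq 0$, all $\beta\in H_{2}(X,\mathbb{Z})$ with $H\cdot\beta>0$, and all $\gamma_{1},\ldots,\gamma_{r}\in\Theta$.
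 \end{maintheorem}

 The proof has three steps.
 We first bound the contribution of each component of the intrinsic normal cone by an intersection number of nef bundles.
 Such numbers are monotone under generically injective maps, so they can be estimated on a different compactification of that component.
 We then record a stable map by its first order jets at the $d=H\cdot\beta$ points where it meets a general hyperplane.
 This places the cone in a projective bundle over $\Mbar_{g,r+d}$, where it is controlled by equations whose degrees are independent of $g$ and $d$.
 Finally, a B\'ezout inequality leaves a Hodge integral of size $(2g+r+d)!$, and forgetting the order of the $d$ points divides it by $d!$.

 There are two applications.
 The first concerns the generating functions
 \[
  F_{g}^{+}(\omega,t)=\sum_{H\cdot\beta>0}\sum_{r\geq 0}\frac{1}{r!}\langle\gamma(t),\ldots,\gamma(t)\rangle_{g,\beta}\,e^{-\omega\cdot\beta},\qquad\gamma(t)=\sum_{\gamma\in\Theta}t_{\gamma}\gamma.
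 \]
 For $\tau>0$, let $\Omega_{\tau}$ be the set of $\omega\in\operatorname{NS}(X)_{\mathbb{C}}$ such that $\operatorname{Re}\omega-\tau H$ is ample.

 \begin{mainproposition}[Proposition \ref{proposition:potentials}]
  There exist $A,\tau,\epsilon>0$ such that, for every $g$, the series $F_{g}^{+}$ converges absolutely for $\omega\in\Omega_{\tau}$ and $|t_{\gamma}|<\epsilon$, and satisfies $|F_{g}^{+}|\leq A^{g}(2g)!$ there.
 \end{mainproposition}

 The second concerns Calabi--Yau threefolds, by which we mean smooth projective threefolds with trivial canonical bundle and $H^{1}(X,\cO_{X})=0$.

 \begin{maintheorem}[Theorem \ref{theorem:borel}]
  \label{mainBorel}
  Let $(X,H)$ be a polarized Calabi--Yau threefold.
  There exist $\tau,\rho>0$ such that the Borel transform
  \[
   \widehat{F}(z,\omega)=\sum_{g\geq 2}\frac{F_{g}(\omega)}{(2g-2)!}\,z^{2g-2}
  \]
  converges to a holomorphic function on $\{|z|<\rho\}\times\Omega_{\tau}$.
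  If $\chi_{\mathrm{top}}(X)\neq 0$ then its radius of convergence in $z$ is finite for almost every $\omega\in\Omega_{\tau}$.
 \end{maintheorem}

 Thus the function whose singularities are the subject of the above prediction exists on every Calabi--Yau threefold.
 We do not prove that it continues analytically beyond this disc, and we do not identify any Stokes constants.
 The $\Gamma$-BMT inequality motivates the problem but is not used in the proofs.

\subsection*{Relation to other work}
 In a fixed genus, convergence has been studied where the invariants can be computed.
 Examples are the work of Iritani~\cite{Iri} using quantum Lefschetz and of Coates--Iritani~\cite{CI} using semisimplicity; see also the bounds and conjectures collected by Zinger~\cite{Zin}.
 The point of Theorem \ref{mainBound} is the dependence on the genus.
 Bounds of order $(2g)!$ are known for topological recursion~\cite{BEG}, which governs toric Calabi--Yau threefolds.
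 For compact Calabi--Yau threefolds there is extensive numerical evidence in hypergeometric examples~\cite{GKKM,DK}.
 Our argument uses no mirror, torus action, or degeneration of $X$.

 Several ingredients are classical.
 Describing meromorphic functions by their polar parts over $\Mbar_{g,d}$ is the idea of Ekedahl--Lando--Shapiro--Vainshtein~\cite{ELSV}.
 The positivity we need goes back to Bloch--Gieseker and Fulton--Lazarsfeld~\cite{FL}.
 Our comparisons use MacPherson's graph construction and a form of the refined B\'ezout theorem~\cite{Ful}.
 The expression of virtual classes through Segre classes of cones is discussed by Siebert~\cite{Sie}.
 The only numerical input is Aggarwal's bound for $\psi$-integrals~\cite{Agg}.

\subsection*{Notation}
 We work over $\mathbb{C}$, and varieties are integral.
 A \emph{projective stack} is a proper Deligne--Mumford stack with projective coarse space.
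 An integral projective stack has a finite cover by a projective variety, and we pass to such covers freely when comparing intersection numbers.
 The symbol $\int$ denotes the degree of the zero-dimensional part of a class.

 For a vector bundle $F$, we write $\PP(F)$ for the bundle of lines in $F$, so $\cO(1)$ is nef when $F^{\vee}$ is nef.
 The total Segre class of a bundle $U$ is $s(U)=c(U^{\vee})^{-1}$.
 We use the same letter for a line bundle and its first Chern class.

 On $\Mbar_{g,m}$, we write $\EE$ for the Hodge bundle and $\psi_{i}$ for the cotangent lines.
 These bundles are nef~\cite[Chapter XIV]{ACG}.
 We set
 \[
  \langle\gamma_{1},\ldots,\gamma_{r}\rangle_{g,\beta}=\int_{[\Mbar_{g,r}(X,\beta)]^{\mathrm{vir}}}\prod_{i}\ev_{i}^{*}\gamma_{i},
 \]
 and write $N_{g,\beta}$ for this number when $r=0$.
 The constant $A$ may increase from line to line, but it never depends on $g$, $r$, or $\beta$.

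\section{Preliminaries}

\subsection{Nef vector bundles}
 Pullbacks, quotients, extensions, and tensor products of nef bundles are nef~\cite[Section 6.2]{Laz}.

 \begin{definition}
  A \emph{positive class} on a projective stack is a linear combination, with nonnegative coefficients, of products of Chern classes and Segre classes of nef bundles.
 \end{definition}

 \begin{lemma}[cf. \cite{FL}]
  \label{lemma:positive}
  If $P$ is a positive class on an integral projective stack $\Sigma$ then $\int_{\Sigma}P\geq 0$.
 \end{lemma}
 \begin{proof}
  We may assume that $\Sigma$ is a variety and $P$ is a monomial of degree $\dim\Sigma$.
  The class $s_{j}(U)$ is the pushforward of a power of $\cO(1)$ from $\PP(U^{\vee})$.
  The class $c_{j}(U)$ is the pushforward of the top Chern class of $U\boxtimes\cO(1)$ from $\Sigma\times\PP^{\rk U-j}$.
  Taking fiber products and direct sums, $\int_{\Sigma}P$ becomes the top Chern number of a nef bundle whose rank is the dimension of its base.
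  This is nonnegative by \cite[Theorem 8.2.1]{Laz}.
 \end{proof}

 The next lemma is what allows us to change compactifications.

 \begin{lemma}
  \label{lemma:monotone}
  Let $\varphi:U\to U'$ be a generically injective map of nef bundles on an integral projective stack $\Sigma$.
  For every positive class $P$ and every $j$,
  \[
   \int_{\Sigma}P\,c_{j}(U)\leq\int_{\Sigma}P\,c_{j}(U'),\qquad\int_{\Sigma}P\,s_{j}(U)\leq\int_{\Sigma}P\,s_{j}(U').
  \]
 \end{lemma}
 \begin{proof}
  Consider the Grassmann bundle of subspaces of $U\oplus U'$ of dimension $\rk U$.
  Its universal quotient $\mathcal{Q}$ is nef.
  For $t\in\mathbb{C}$, the graph of $t\varphi$ is a section along which $\mathcal{Q}\cong U'$.
  As $t\to\infty$, these sections specialize to an effective cycle.
  One of its components is the closure $\Sigma'$ of the rational section $0\oplus\varphi(U)$, and $\Sigma'\to\Sigma$ is birational.
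  On $\Sigma'$ the universal subbundle lies in $U'$, so $\mathcal{Q}|_{\Sigma'}=U\oplus U''$ for a quotient bundle $U''$ of $U'$.
  Applying Lemma \ref{lemma:positive} twice gives
  \[
   \int_{\Sigma}P\,c_{j}(U')\geq\int_{\Sigma'}P\,c_{j}(U\oplus U'')\geq\int_{\Sigma}P\,c_{j}(U).
  \]
  The same argument applies to $s_{j}$.
 \end{proof}

 We also need a B\'ezout inequality.
 Its right side does not involve $U$.

 \begin{lemma}
  \label{lemma:bezout}
  Let $Y$ be an integral projective stack and let $U\to\Lambda$ be a nonzero map from a nef bundle to a nef line bundle.
  Let $Z$ be a reduced union of irreducible components of its zero locus, all of codimension $k$.
  Then $\int_{Z}P\leq\int_{Y}P\Lambda^{k}$ for every positive class $P$ on $Y$.
 \end{lemma}
 \begin{proof}
  Blow up the zero scheme and let $\Delta$ be the exceptional divisor.
  The line bundle $\Lambda'=\Lambda(-\Delta)$ is a quotient of $U$, so it is nef.
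  Since $\Lambda^{k}=\Lambda'^{k}+\Delta\sum_{i=0}^{k-1}\Lambda^{i}\Lambda'^{k-1-i}$, Lemma \ref{lemma:positive} gives
  \[
   \int_{Y}P\Lambda^{k}\geq\int_{\Delta}P\Lambda'^{k-1}.
  \]
  Each component $Z_{0}$ of $Z$ is dominated by a component of $\Delta$.
  Its general fiber has dimension $k-1$ and $\Lambda'$ is ample on it, so this component contributes at least $\int_{Z_{0}}P$.
  The remaining components contribute nonnegatively.
 \end{proof}

\subsection{Cones}
 Let $F$ be a vector bundle on a projective stack and let $Z$ be an effective cycle on $F$ whose components are cones.
 Write $\overline{Z}$ for its closure in $\PP(\cO\oplus F)$, write $\xi=\cO(1)$, and let $s_{F}(Z)$ be the pushforward of $\sum_{i}\xi^{i}\cap\overline{Z}$ to the base.
 If $Z$ is pure dimensional then, by \cite[Example 4.1.8]{Ful},
 \begin{equation}
  \label{equation:gysin}
  0_{F}^{!}Z=\{c(F)\cap s_{F}(Z)\}_{\dim Z-\rk F}.
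 \end{equation}

 The following lemma compares two presentations of one cone, where the second presentation is only valid generically.

 \begin{lemma}
  \label{lemma:cones}
  Let $E,F,V$ be vector bundles on a projective variety, with $E^{\vee}$ and $F^{\vee}$ nef.
  Suppose $F\to V$ is surjective with kernel $R$, and $E\to V$ is generically surjective.
  Let $Z$ be an effective cycle of cones in the generic fiber of $V$, and let $Z_{E},Z_{F}$ be the closures of its pullbacks to $E,F$.
  For every positive class $P$,
  \[
   \int P\cap s_{F}(Z_{F})\leq\int P\,s(R^{\vee})\cap s_{E}(Z_{E}).
  \]
 \end{lemma}
 \begin{proof}
  We may assume $Z$ is integral.
  The fiber product $G=E\times_{V}F$ is a subbundle of $E\oplus F$, so $G^{\vee}$ is nef.
  It fits into an exact sequence $0\to R\to G\to E\to 0$.
  If $Z_{G}$ is the pullback of $Z_{E}$ then $s_{G}(Z_{G})=s(R^{\vee})\cap s_{E}(Z_{E})$ by \cite[Example 4.1.6]{Ful}.

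  The projection $Z_{G}\to Z_{F}$ is dominant, and its general fiber is an affine linear space of dimension $k=\rk G-\rk F$.
  Let $\Sigma$ be the closure of its graph in $\overline{Z}_{G}\times\overline{Z}_{F}$.
  The map $\cO\oplus G\to\cO\oplus F$ induces a nonzero map of tautological lines on $\Sigma$, and hence a nonzero map $\xi_{F}\to\xi_{G}$.
  By the projection formula and Lemma \ref{lemma:monotone},
  \[
   \int_{\overline{Z}_{F}}P\xi_{F}^{i}=\int_{\Sigma}P\xi_{F}^{i}\xi_{G}^{k}\leq\int_{\overline{Z}_{G}}P\xi_{G}^{i+k}.
  \]
  Summing over $i$ proves the lemma.
 \end{proof}

\subsection{Hodge integrals}
 By \cite[Proposition 1.2]{Agg}, for $m\geq 1$ and $2g-2+m>0$ we have
 \begin{equation}
  \label{equation:aggarwal}
  \int_{\Mbar_{g,m}}\psi_{1}^{a_{1}}\cdots\psi_{m}^{a_{m}}\leq\left(\frac{3}{2}\right)^{m-1}\frac{(6g+2m-5)!!}{24^{g}\,g!\prod_{i}(2a_{i}+1)!!}.
 \end{equation}

 \begin{lemma}
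  \label{lemma:hodge}
  For every integer $w\geq 1$ there exists $A$ such that, for all $g\geq 0$ and $m\geq 3$,
  \[
   \int_{\Mbar_{g,m}}\frac{c(\EE)^{w}s(\EE)^{w}}{\prod_{i=1}^{m}(1-\psi_{i})^{w}}\leq A^{g+m}(2g+m)!.
  \]
 \end{lemma}
 \begin{proof}
  Call the integrand $P$ and add $g$ marked points.
  For $m<k\leq m+g$, let $\widetilde{\psi}_{k}$ be the pullback of $\psi_{k}$ from $\Mbar_{g,k}$ to $\Mbar_{g,m+g}$.
  Then
  \begin{align*}
   \frac{(3g+m-3)!}{(2g+m-3)!}\int_{\Mbar_{g,m}}P
   &\stackrel{(1)}{=}\int_{\Mbar_{g,m+g}}P\prod_{k>m}\widetilde{\psi}_{k}\\
   &\stackrel{(2)}{\leq}\int_{\Mbar_{g,m+g}}\prod_{i=1}^{m+g}(1-\psi_{i})^{-2w-1}\\
   &\stackrel{(3)}{\leq}A^{g+m}\,\frac{(4g+m-2)!}{g!}.
  \end{align*}
  Here are the reasons for the three steps.
  \begin{enumerate}
   \item The pushforward of $\psi_{k}$ from $\Mbar_{g,k}$ to $\Mbar_{g,k-1}$ is $2g+k-3$.
   \item Every pulled back cotangent line has a nonzero map to the corresponding cotangent line of $\Mbar_{g,m+g}$.
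   The evaluation map $\EE\to\bigoplus_{k>m}\psi_{k}$ is generically an isomorphism.
   Apply Lemma \ref{lemma:monotone} to one factor at a time, and note that $x(1+x)^{w}(1-x)^{-w}$ is coefficientwise at most $(1-x)^{-2w-1}$.
   \item The dimension is $l=4g+m-3$, and the coefficients of the monomials of degree $l$ sum to at most $2^{l+(2w+1)(m+g)}$.
   Now use \eqref{equation:aggarwal} and $(2k-1)!!\leq 2^{k}k!$.
  \end{enumerate}
  The lemma follows because $(4g+m-2)!\leq 2^{4g+m}\,g!\,(3g+m-2)!$.
 \end{proof}

\section{A bound for the virtual class}
 In this section we prove Theorem \ref{mainBound}.
 Write $n=\dim X\geq 1$.

\subsection{Choice of polarization}
 Theorem \ref{mainBound} is unaffected by replacing $H$ with a multiple.
 We embed $X\subseteq\PP^{N}$ by the complete linear system $|H|$ and write $\mathcal{N}$ for the normal bundle.

 \begin{lemma}
  \label{lemma:polarization}
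  We may assume that $H=aH_{0}$, where $H_{0}$ is very ample and $a\geq 3$, and that the following statements hold for some integers $b,u\geq 1$.
  \begin{enumerate}
   \item There is an exact sequence $\cO(-H)^{u}\to\cO(-H_{0})^{b}\to T_{X}\to 0$.
   There is also a surjection $\cO(-H)^{u}\to\cO(-H_{0})^{b}$.
   \item $\mathcal{N}(-2H)$ is a subbundle of a direct sum of copies of $\cO(-H_{0})$.
   \item Each element of $\Theta$ is a linear combination of monomials in the Chern classes of globally generated subbundles of $\cO(H)^{u}$.
  \end{enumerate}
 \end{lemma}
 \begin{proof}
  Let $H_{0}$ be a very ample multiple of the given polarization such that $T_{X}(H_{0})$ is globally generated.
  Then (1) holds for $a\gg 0$.
  The algebraic classes are spanned by monomials in the Chern classes of globally generated bundles.
  Any such bundle is a subbundle of some $\cO(H)^{u}$ when $a\gg 0$, which gives (3).

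  For (2), let $I$ be the ideal of the diagonal in $X\times X$.
  The bundle $\mathcal{N}^{\vee}(H)$ is the kernel of the first jet map on $H^{0}(H)\otimes\cO_{X}$, so it equals $\mathrm{pr}_{1*}(I^{2}\otimes\mathrm{pr}_{2}^{*}H)$.
  Fix a surjection onto $I^{2}$ from a sum of copies of $\cO(-kH_{0})\boxtimes\cO(-kH_{0})$.
  By relative Serre vanishing, $\mathcal{N}^{\vee}(H)$ is a quotient of a sum of copies of $\cO(-kH_{0})$ for $a\gg 0$.
  Taking $a>k$ and dualizing proves (2).
 \end{proof}

 We also fix $e$ such that the scheme $X\subseteq\PP^{N}$ is cut out by forms of degree $e$.

\subsection{Nef bundles on the space of stable maps}
 Fix $g,r,\beta$ with $d=H\cdot\beta>0$, so that $d\geq 3$.
 Write $M=\Mbar_{g,r}(X,\beta)$, with universal curve $\pi$ and universal map $f$.

 \begin{lemma}
  \label{lemma:semipositive}
  Let $L$ be the pullback under $f$ of a very ample line bundle.
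  Then $R^{1}\pi_{*}L^{-1}$ is a vector bundle, and its dual $\pi_{*}(\omega_{\pi}\otimes L)$ is nef.
 \end{lemma}
 \begin{proof}
  The fibers of $\pi$ are connected and $f$ is nonconstant, so $L^{-1}$ has no sections on any fiber.
  This gives the first assertion.

  To test nefness, pull back to a smooth projective curve $T$.
  A general section $x$ of the very ample bundle vanishes at distinct smooth unmarked points $p_{i}$ of the general fiber.
  After a finite cover of $T$, we can mark these points and extend to a family of stable maps over $T$.
  This only inserts contracted rational components, so it does not change $\pi_{*}(\omega_{\pi}\otimes L)$.
  Multiplication by $x$ gives a generically bijective map
  \[
   \pi_{*}\omega_{\pi}\left(\textstyle\sum p_{i}\right)\to\pi_{*}(\omega_{\pi}\otimes L).
  \]
  The source is an extension of a trivial bundle by the Hodge bundle, so it is nef.
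  Since $T$ is a curve, the target is nef.
 \end{proof}

 We set
 \[
  W=\pi_{*}(\omega_{\pi}\otimes f^{*}H),\qquad F=R^{1}\pi_{*}f^{*}\cO(-H_{0})^{b},\qquad\Ob=R^{1}\pi_{*}f^{*}T_{X}.
 \]
 The bundles $W$ and $F^{\vee}$ are nef.
 The functor $R^{1}\pi_{*}f^{*}$ is right exact, so Lemma \ref{lemma:polarization}(1) gives an exact sequence and a subbundle inclusion
 \begin{equation}
  \label{equation:presentation}
  (W^{\vee})^{u}\to F\to\Ob\to 0,\qquad F^{\vee}\subseteq W^{u}.
 \end{equation}
 Both are compatible with base change.

 Let $\mathfrak{M}$ be the stack of prestable $r$-pointed curves of genus $g$.
 The virtual class is defined by the embedding
 \[
  \mathfrak{C}\subseteq\mathfrak{E}=h^{1}/h^{0}(R\pi_{*}f^{*}T_{X})
 \]
 of the intrinsic normal cone of $M\to\mathfrak{M}$~\cite{Beh,BF}.
 The surjection $\cO(-H_{0})^{b}\to T_{X}$ induces a smooth surjection $F\to\mathfrak{E}$.
 If $Z_{F}$ is the pullback of the cycle $[\mathfrak{C}]$ then $[M]^{\mathrm{vir}}=0_{F}^{!}Z_{F}$.

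 Choose a general hyperplane $\{x_{0}=0\}$ and let $D\subseteq X$ be the corresponding smooth divisor.
 Let $M^{\circ}\subseteq M$ be the open substack on which the scheme $f^{-1}(D)$ consists of $d$ distinct smooth unmarked points.
 Since $\mathfrak{C}$ has finitely many components, Bertini's theorem lets us assume that $M^{\circ}$ meets the image of each of them.
 The hyperplane depends on $(g,r,\beta)$, but none of our constants will depend on the hyperplane.

 Write $T_{D}=T_{X}(-\log D)(-2D)\subseteq T_{X}$.
 The logarithmic tangent bundle of $\PP^{N}$ along a hyperplane is $\cO(1)^{N}$, so there is an exact sequence
 \[
  0\to T_{D}\to\cO(-H)^{N}\to\mathcal{N}(-2H)\to 0.
 \]
 By Lemma \ref{lemma:polarization}(2), none of these bundles has sections after pullback along a nonconstant stable map.
 Therefore
 \begin{equation}
  \label{equation:E}
  E=R^{1}\pi_{*}f^{*}T_{D}\subseteq(W^{\vee})^{N}
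 \end{equation}
 is a subbundle on all of $M$, and $E^{\vee}$ is nef.
 Over $M^{\circ}$, the map $f^{*}T_{D}\to f^{*}T_{X}$ is injective on each fiber with finitely supported cokernel.
 Hence $E\to\mathfrak{E}$ is a smooth surjection there.
 Let $Z_{E}$ be the closure in $E$ of the pullback of $[\mathfrak{C}]$ to $E|_{M^{\circ}}$.

 \begin{lemma}
  \label{lemma:firstEstimate}
  Suppose that each $\gamma_{i}$ is one of the finitely many monomials used in Lemma \ref{lemma:polarization}(3), of codimension $k_{i}$.
  Set $h=\prod_{i}\ev_{i}^{*}H^{k_{i}}$.
  Then
  \[
   \left|\langle\gamma_{1},\ldots,\gamma_{r}\rangle_{g,\beta}\right|\leq A^{r}\int h\,c(W)^{u}s(W)^{u}\cap s_{E}(Z_{E}).
  \]
 \end{lemma}
 \begin{proof}
  The class $\gamma=\prod_{i}\ev_{i}^{*}\gamma_{i}$ is positive, and $c_{j}(F)=(-1)^{j}c_{j}(F^{\vee})$.
  By \eqref{equation:gysin} and Lemma \ref{lemma:positive}, the left side is at most $\int\gamma\,c(F^{\vee})\cap s_{F}(Z_{F})$.

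  We bound this number one component $\mathfrak{Z}$ of $\mathfrak{C}$ at a time.
  Its image in $M$ is closed and irreducible.
  Choose a generically finite cover of this image by a projective variety $\Sigma$ such that the pullback of $\Ob$, modulo torsion, is a vector bundle $V$.
  Then $F\to V$ is surjective.
  The map $E\to V$ is generically surjective because the generic point $\eta$ of $\Sigma$ maps to $M^{\circ}$.
  The fiber of $\mathfrak{E}$ at $\eta$ is the product of $V_{\eta}$ with the classifying stack of a vector group.
  Thus the components of $Z_{F}$ and $Z_{E}$ corresponding to $\mathfrak{Z}$, which occur with the same multiplicity, are pulled back over $\eta$ from one cycle of cones in $V_{\eta}$.
  Lemma \ref{lemma:cones} therefore bounds the contribution of $\mathfrak{Z}$ by the integral of
  \[
   \gamma\,c(F^{\vee})\,s(R^{\vee}),\qquad R=\ker(F\to V),
  \]
  against the Segre class of the corresponding component of $Z_{E}$, computed over $\Sigma$ and divided by the degree of the cover.

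  The bundle $R^{\vee}$ is nef, being a quotient of $F^{\vee}$.
  By \eqref{equation:presentation}, both $F^{\vee}$ and $R^{\vee}$ have generically injective maps to $W^{u}$.
  Lemma \ref{lemma:monotone} lets us replace $c(F^{\vee})s(R^{\vee})$ by $c(W)^{u}s(W)^{u}$.
  Together with Lemma \ref{lemma:polarization}(3), it also lets us replace each $\gamma_{i}$ by $u^{k_{i}}H^{k_{i}}$, where $k_{i}\leq n$.
  Summing over $\mathfrak{Z}$ finishes the proof.
 \end{proof}

\subsection{Jets along a hyperplane}
 Let $\widetilde{M}\to M^{\circ}$ be the \'etale cover of degree $d!$ which orders the points $p_{1},\ldots,p_{d}$ of $f^{-1}(D)$, and write $p=\sum p_{i}$.
 Each noncontracted component contains at least three of these points.
 Hence the domain, with all $r+d$ markings, is a stable curve, and we obtain $\widetilde{M}\to\Mbar=\Mbar_{g,r+d}$.

 On $\Mbar$, with universal curve $\pi:\mathcal{C}\to\Mbar$, consider the vector bundles
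 \[
  W'=\pi_{*}\omega_{\pi}(p),\qquad B=\pi_{*}\left(\cO(p)|_{2p}\right)^{N},\qquad Q=R^{1}\pi_{*}\cO(-p)^{N}=(W'^{\vee})^{N}.
 \]
 The bundle $W'$ is an extension of $\cO^{d-1}$ by $\EE$.
 For $k\geq 1$, the dual of $\pi_{*}(\cO(kp)|_{2p})$ is filtered by the line bundles $\psi_{p_{i}}^{k}$ and $\psi_{p_{i}}^{k-1}$, so it is nef.
 In particular, $W'$, $B^{\vee}$, and $Q^{\vee}$ are nef, and
 \begin{equation}
  \label{equation:classes}
  c(W')=c(\EE),\qquad s(W')=s(\EE),\qquad s(B^{\vee})=\prod_{i=1}^{d}(1-\psi_{p_{i}})^{-N}.
 \end{equation}
 Let $\delta:B\to Q$ be the connecting map for $0\to\cO(-p)\to\cO(p)\to\cO(p)|_{2p}\to 0$.
 Since $H^{0}(\cO(-p))=0$ on every fiber, the zero scheme of $\delta$ in the total space of $B$ parameterizes global sections of $\cO(p)^{N}$.

 Over $\widetilde{M}$, the section $x_{0}$ identifies $f^{*}H$ with $\cO(p)$, and so $W$ with $W'$.
 The map $f$ is recorded by the section $y=(x_{1}/x_{0},\ldots,x_{N}/x_{0})$ of $\cO(p)^{N}$.
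 Let $\mathcal{X}$ be the locus in the total space of $\cO(p)^{N}$ where $(1,y)$ is nonzero and satisfies the equations of $X$; here $1$ is the canonical section of $\cO(p)$.
 Equivalently,
 \[
  \mathcal{X}=\mathcal{C}\times_{[\mathbb{A}^{1}/\mathbb{G}_{m}]}X,
 \]
 where the two maps are given by the divisors $p$ and $D$.
 Since $D$ is smooth, $\mathcal{X}\to\mathcal{C}$ is smooth with relative tangent bundle $T_{X}(-\log D)$.
 The stack $\widetilde{M}$ parameterizes the sections of $\mathcal{X}$ of class $\beta$.

 Let $J\subseteq B$ be the stack of sections of $\mathcal{X}$ over $2p$.
 It is smooth over $\Mbar$ of relative dimension $2nd$.
 Restriction to $2p$ is a closed immersion $\widetilde{M}\to J$, whose image is defined by $\delta=0$ and by the equations of $X$ on the resulting global section.
 Write $S$ for its normal cone.

 \begin{lemma}
  \label{lemma:jets}
  The following statements hold.
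  \begin{enumerate}
   \item $\widetilde{M}$ is open in the zero scheme of the section $\delta|_{J}$ of $Q$.
   In particular, $\delta$ embeds $S$ in $Q|_{\widetilde{M}}$.
   \item Under this embedding and \eqref{equation:E}, the cycle $[S]$ is the pullback of $Z_{E}$ to $\widetilde{M}$.
  \end{enumerate}
 \end{lemma}
 \begin{proof}
  We use the derived stacks of maps and of sections.
  Their tangent complexes give the usual obstruction theories, functorially; see \cite{STV}.
  The description of $\widetilde{M}$ by sections of $\mathcal{X}$ holds in derived families too, because $f^{-1}(D)$ is finite \'etale over the base.
  The restriction map to $J$ has relative tangent complex
  \[
   R\pi_{*}\left(f^{*}T_{X}(-\log D)(-2p)\right)=E[-1].
  \]
  If $I$ is the ideal of $\widetilde{M}$ in $J$, we obtain a surjection $E^{\vee}\to I/I^{2}$, and hence an embedding $S\subseteq E$.

  The map from $E[-1]$ to the tangent complex $R\pi_{*}f^{*}T_{X}$ over $\mathfrak{M}$ is induced by $T_{D}\subseteq T_{X}$.
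  Its cone is the tangent bundle $T$ of the smooth map $J\to\mathfrak{M}$.
  Therefore, over $\widetilde{M}$, the inclusion $\mathfrak{C}\subseteq\mathfrak{E}$ is $[S/T]\subseteq[E/T]$.
  So $[S]$ is the pullback of $Z_{E}$.

  Now apply functoriality to $\mathcal{X}\subseteq\cO(p)^{N}$.
  The derived stack of sections of $\cO(p)^{N}$ is the derived zero locus of $\delta$ in $B$.
  It follows that the composite $Q^{\vee}\to E^{\vee}\to I/I^{2}$, whose first arrow is dual to \eqref{equation:E}, is given by $\delta$.
  Both arrows are surjective, so $\delta$ generates $I$ near $\widetilde{M}$ by Nakayama's lemma.
  This proves (1) and shows that the two embeddings of $S$ in $Q$ agree, which proves (2).
 \end{proof}

 Consider the projective bundles
 \[
  Y=\PP(\cO\oplus B),\qquad Y'=\PP(\cO\oplus B\oplus Q)
 \]
 over $\Mbar$.
 On each of them, $\zeta=\cO(1)$ is nef.
 Lemma \ref{lemma:jets} places $S$ in $B\oplus Q\subseteq Y'$.
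 We write $\overline{S}$ for the closure of the cycle $[S]$ in $Y'$.

 \begin{lemma}
  \label{lemma:degree}
  Let $P$ be a polynomial, with nonnegative coefficients, in $\zeta$ and in positive classes on $\Mbar$.
  Then
  \[
   \int_{\overline{S}}P\leq\int_{Y}P\,(e\zeta)^{2(N-n)d}.
  \]
 \end{lemma}
 \begin{proof}
  Let $\overline{J}$ be the closure of $J$ in $Y$.
  For $t\in\mathbb{C}$, the linear map $(v,y)\mapsto(v,y,t\delta(y))$ gives an embedding $\iota_{t}:Y\to Y'$ over $\Mbar$ with $\iota_{t}^{*}\zeta=\zeta$.
  As $t\to\infty$, the cycles $\iota_{t*}[\overline{J}]$ specialize to an effective cycle.
  Over $J$, these are the graphs of $t\delta$, and their limit is the normal cone to the zero scheme of $\delta|_{J}$ by \cite[Remark 5.1.1]{Ful}.
  By Lemma \ref{lemma:jets}(1), the limit is thus the sum of $\overline{S}$ and an effective cycle.
  Hence $\int_{\overline{S}}P\leq\int_{\overline{J}}P$.

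  Each equation of $X$ of degree $e$ gives a section of $\pi_{*}(\cO(ep)|_{2p})\otimes\zeta^{e}$ on $Y$.
  Together they form a map from a nef bundle to $\zeta^{e}$.
  The stack $J$ is open in its zero locus and has codimension $2(N-n)d$ in $Y$.
  We conclude by Lemma \ref{lemma:bezout}.
 \end{proof}

\subsection{Comparing the compactifications}
 We have now compactified the same cone in two ways.
 The limits in $\PP(\cO\oplus E)$ carry stable maps, and the limits in $Y'$ carry stable pointed curves.
 The next lemma shows that the nef bundles of the first compactification are dominated by those of the second.
 As before, $\xi$ denotes $\cO(1)$ on $\PP(\cO\oplus E)$.

 \begin{lemma}
  \label{lemma:comparison}
  Let $\Sigma$ be a normal projective variety with a morphism from a dense open subset to $S$.
  Assume that the induced maps to $\PP(\cO\oplus E)$ and $Y'$ extend to $\Sigma$.
  Then there are generically injective maps on $\Sigma$
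  \[
   \ev_{i}^{*}H\to\zeta,\qquad W\to W'\otimes\zeta,\qquad\xi\to\zeta^{2}.
  \]
 \end{lemma}
 \begin{proof}
  Let $\Delta$ be the pullback of the divisor at infinity of $Y'$, so that $\zeta=\cO(\Delta)$.
  The tautological rational sections of $B$ and $Q$ have poles bounded by $\Delta$.
  The first two maps are defined generically by division by $x_{0}$.
  Since $\Sigma$ is normal, it is enough to show that they are regular over the local ring $R$ of each prime divisor.

  Let $t$ be a uniformizer of $R$ and let $m$ be the order of $\Delta$.
  Over $R$ we have a stable map $f:C\to X$ and a stable pointed curve $C'$, where $C$ and $C'$ have the same generic fiber.
  Write $y_{j}=x_{j}/x_{0}$ for $0\leq j\leq N$.
  We claim that
  \begin{equation}
   \label{equation:poles}
   t^{m}y_{j}\in H^{0}(C',\cO(p)).
  \end{equation}
  This is clear for $j=0$.
  For $j>0$, the restriction of $t^{m}y_{j}$ to $2p$ is regular by the definition of $m$.
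  Choose $k\geq 0$ minimal such that $t^{m+k}y_{j}$ is a regular section.
  If $k>0$ then its reduction is a nonzero section of $\cO(p)$ on the special fiber which vanishes on $2p$.
  This is impossible, and \eqref{equation:poles} follows.

  The first $r$ markings of $C'$ are disjoint from $p$, and the $x_{j}$ generate $\ev_{i}^{*}H$.
  Evaluating \eqref{equation:poles} at these markings gives the first map.

  For the second map, let $\eta\in H^{0}(C,\omega_{C/R}\otimes f^{*}H)$.
  We must show that $t^{m}\eta/x_{0}$ is a regular section of $\omega_{C'/R}(p)$.
  It is regular on the generic fiber, and the special fiber of $C'$ is reduced.
  So it suffices to check this in the local ring $R'$ of $C'$ at a generic point of the special fiber.
  This is a discrete valuation ring with uniformizer $t$, essentially smooth over $R$.
  Since $C$ is proper, there is a map $\operatorname{Spec}R'\to C$ extending the generic identification.
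  Near the image of the closed point, some $x_{j}$ generates $f^{*}H$.
  Thus $\eta=x_{j}\eta_{0}$ for a local section $\eta_{0}$ of $\omega_{C/R}$, and $t^{m}\eta/x_{0}=(t^{m}y_{j})\eta_{0}$.
  The first factor lies in $R'$ by \eqref{equation:poles}.

  It remains to see that $\eta_{0}$ pulls back to an element of $\Omega_{R'/R}$.
  This is clear if the closed point maps to a smooth point of $C/R$.
  At a node, $\omega_{C/R}$ is generated \'etale locally by $dz/z$, where $z$ is either of the two branch coordinates.
  Pass to an \'etale extension of $R'$ and choose $z$ with nonzero pullback.
  Then $z=t^{l}v$ for a unit $v$, and $dz/z=dv/v$ is regular.
  This gives the second map.

  Dualizing it gives $Q\to(W^{\vee})^{N}(\Delta)$.
  Therefore, if $v$ is the tautological rational section of $Q$ then $(1,v)$ is a regular section of $(\cO\oplus(W^{\vee})^{N})(2\Delta)$.
  It generically spans the line subbundle $\xi^{-1}\subseteq\cO\oplus E\subseteq\cO\oplus(W^{\vee})^{N}$.
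  So it defines a nonzero map $\zeta^{-2}\to\xi^{-1}$, whose dual is the third map.
 \end{proof}

\subsection{Proof of Theorem \ref{mainBound}}

 \begin{theorem}
  \label{theorem:bound}
  Let $(X,H)$ be a smooth polarized complex projective variety and let $\Theta\subseteq H^{\bullet}(X,\mathbb{Q})$ be a finite set of algebraic classes.
  There exists $A>0$ such that
  \[
   \left|\langle\gamma_{1},\ldots,\gamma_{r}\rangle_{g,\beta}\right|\leq A^{g+r+H\cdot\beta}\,(2g)!\,r!
  \]
  for all $g,r\geq 0$, all $\beta$ with $H\cdot\beta>0$, and all $\gamma_{1},\ldots,\gamma_{r}\in\Theta$.
 \end{theorem}
 \begin{proof}
  By multilinearity, at the cost of a factor $A^{r}$, we may assume that the $\gamma_{i}$ are as in Lemma \ref{lemma:firstEstimate}.
  Set $\ell=g+r+d$ and $U=W'^{u}$.
  The numbers $\rk U$, $\dim S$, and $\dim Y$ are bounded by a fixed multiple of $\ell$.
  We have
  \begin{align*}
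   d!\left|\langle\gamma_{1},\ldots,\gamma_{r}\rangle_{g,\beta}\right|
   &\stackrel{(1)}{\leq}A^{\ell}\,d!\int_{\overline{Z}_{E}}\frac{h\,c(W)^{u}s(W)^{u}}{1-\xi}\\
   &\stackrel{(2)}{\leq}A^{\ell}\int_{\overline{S}}\frac{c(U\otimes\zeta)\,s(U\otimes\zeta)}{1-\zeta}\\
   &\stackrel{(3)}{\leq}A^{\ell}\int_{\overline{S}}\frac{c(U)\,s(U)}{1-\zeta}\\
   &\stackrel{(4)}{\leq}A^{\ell}\int_{Y}\frac{c(U)\,s(U)}{1-\zeta}
   =A^{\ell}\int_{\Mbar_{g,r+d}}\frac{c(\EE)^{u}s(\EE)^{u}}{\prod_{i=1}^{d}(1-\psi_{p_{i}})^{N}}\\
   &\stackrel{(5)}{\leq}A^{\ell}\,(2g+r+d)!.
  \end{align*}
  We explain the five inequalities in turn.
  \begin{enumerate}
   \item This is Lemma \ref{lemma:firstEstimate}.
   \item By Lemma \ref{lemma:jets}(2), the cycle $[S]$ pushes forward to $d!\,Z_{E}$ over $M^{\circ}$, and every component of $Z_{E}$ meets $E|_{M^{\circ}}$.
   For each component of $S$, choose a variety $\Sigma$ as in Lemma \ref{lemma:comparison} which is generically finite and dominant over it.
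   Its contributions to both sides can be computed on $\Sigma$.
   There, Lemmas \ref{lemma:monotone} and \ref{lemma:comparison} let us replace $\ev_{i}^{*}H$ by $\zeta$, the bundle $W$ by $W'\otimes\zeta$, and $\xi$ by $2\zeta$.
   The last replacement costs at most $2^{\dim S}$.
   \item We have
   \[
    c_{j}(U\otimes\zeta)=\sum_{i}\binom{\rk U-i}{j-i}c_{i}(U)\zeta^{j-i},\qquad s_{j}(U\otimes\zeta)=\sum_{i}\binom{\rk U+j-1}{j-i}s_{i}(U)\zeta^{j-i}.
   \]
   Only $j\leq\dim S$ contributes, and the coefficients are at most $2^{\rk U+\dim S}$.
   \item This is Lemma \ref{lemma:degree}, since $e^{2(N-n)d}\leq A^{\ell}$ and $\zeta^{k}/(1-\zeta)$ is coefficientwise at most $1/(1-\zeta)$.
   The equality holds because $1/(1-\zeta)$ pushes forward to $s(B^{\vee})$; see \eqref{equation:classes}.
   \item This is Lemma \ref{lemma:hodge} with $w=\max\{u,N\}$.
  \end{enumerate}
  Finally, $(2g+r+d)!\leq 3^{2g+r+d}(2g)!\,r!\,d!$, and we cancel $d!$.
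 \end{proof}

\section{Application to the topological string series}
 In this section we sum the bound of Theorem \ref{theorem:bound} over curve classes and then over genera.

\subsection{A common domain of convergence}

 \begin{proposition}
  \label{proposition:potentials}
  Let $(X,H)$ and $\Theta$ be as in Theorem \ref{theorem:bound}.
  There exist $A,\tau,\epsilon>0$ such that, for every $g$, the series $F_{g}^{+}$ converges absolutely and uniformly for $\omega\in\Omega_{\tau}$ and $|t_{\gamma}|<\epsilon$, and satisfies $|F_{g}^{+}|\leq A^{g}(2g)!$ there.
 \end{proposition}
 \begin{proof}
  Only effective classes $\beta$ contribute, and they satisfy $|e^{-\omega\cdot\beta}|\leq e^{-\tau H\cdot\beta}$.
  The number $\nu(d)$ of effective classes of degree $d$ grows polynomially, by Kleiman's criterion.
  By Theorem \ref{theorem:bound}, the series is dominated by
  \[
   A^{g}(2g)!\sum_{d\geq 1}\nu(d)\left(Ae^{-\tau}\right)^{d}\sum_{r\geq 0}\left(A\,|\Theta|\,\epsilon\right)^{r}.
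  \]
  The two sums do not depend on $g$, and their product is at most one when $\epsilon$ is small and $\tau$ is large.
 \end{proof}

\subsection{Proof of Theorem \ref{mainBorel}}
 Assume $X$ is a Calabi--Yau threefold.
 For $g\geq 2$ we have $F_{g}(\omega)=N_{g,0}+F_{g}^{+}(\omega,0)$.
 By \cite{FP}, the constant maps contribute
 \[
  N_{g,0}=(-1)^{g}\chi_{\mathrm{top}}(X)\frac{|B_{2g}B_{2g-2}|}{4g(2g-2)(2g-2)!},
 \]
 where the $B_{k}$ are the Bernoulli numbers.
 Since $|B_{2g}|\sim 2(2g)!/(2\pi)^{2g}$, if $\chi_{\mathrm{top}}(X)\neq 0$ then
 \begin{equation}
  \label{equation:constantMaps}
  \lim_{g\to\infty}\left(\frac{|N_{g,0}|}{(2g)!}\right)^{1/2g}=\frac{1}{4\pi^{2}}.
 \end{equation}

 \begin{theorem}
  \label{theorem:borel}
  Let $(X,H)$ be a polarized Calabi--Yau threefold.
  There exist $\tau,\rho>0$ such that $\widehat{F}(z,\omega)$ converges to a holomorphic function on $\{|z|<\rho\}\times\Omega_{\tau}$.
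  If $\chi_{\mathrm{top}}(X)\neq 0$ then its radius of convergence in $z$ is finite for almost every $\omega\in\Omega_{\tau}$.
 \end{theorem}
 \begin{proof}
  By Proposition \ref{proposition:potentials} and the formula for $N_{g,0}$, each $F_{g}$ is holomorphic on $\Omega_{\tau}$ with $|F_{g}|\leq A^{g}(2g)!$.
  This proves the first assertion with $\rho=A^{-1/2}$.

  Assume $\chi_{\mathrm{top}}(X)\neq 0$ and fix $\omega\in\Omega_{\tau}$.
  The series $\sum_{\beta}N_{g,\beta}e^{-\omega\cdot\beta}x^{H\cdot\beta}$ is holomorphic near the closed unit disc in $x$, and its value at $x=0$ is $N_{g,0}$.
  Set
  \[
   v_{g}(\theta)=\frac{1}{2g}\log\frac{A^{g}(2g)!}{|F_{g}(\omega+i\theta H)|}\geq 0.
  \]
  Jensen's inequality and \eqref{equation:constantMaps} show that $\int_{0}^{2\pi}v_{g}(\theta)\,d\theta$ is bounded independently of $g$.
  By Fatou's lemma, $\liminf_{g}v_{g}(\theta)<\infty$ for almost every $\theta$.
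  For such $\theta$, the series $\widehat{F}(z,\omega+i\theta H)$ has finite radius of convergence.
  The second assertion follows from Fubini's theorem.
 \end{proof}

 We close by translating this into DT theory.
 Let $\Phi_{\beta}(q)$ be the coefficient of the class $\beta\neq 0$ in the logarithm of the reduced rank one DT partition function.
 It is a rational function of $q$ by \cite{Bri}, and by \cite{Par} its Laurent expansion at $q=-1$ is
 \[
  \Phi_{\beta}(-e^{i\lambda})=\sum_{g}N_{g,\beta}\lambda^{2g-2}.
 \]
 So Theorem \ref{theorem:borel} says that the expansion of the connected rank one DT series at $q=-1$ can be summed over all curve classes, and that the sum has a convergent Borel transform.
 By \cite[Theorem C]{Rek} or \cite[Theorem 1.3]{LLPZ}, the holomorphic functions $F_{0}^{+}$, $F_{1}^{+}$, and $\widehat{F}$ then determine the generalized DT invariants of $(X,H)$ in every rank, through the Feyzbakhsh--Thomas formulas.

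\end{document}
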